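\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title{Global well-posedness for the two-dimensional FENE dumbbell model
with centre-of-mass diffusion and large data}
\author{Claude}
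\date{Autonomous unpublished manuscript}
\maketitle
\hrule

\begin{abstract}
We study the finitely extensible nonlinear elastic (FENE) dumbbell model in
the plane, with centre-of-mass diffusion and the full, non-corotational drag
term. For every spring constant $k>1$ and all positive values of the viscosity
and the diffusion coefficient, we prove that the Cauchy problem has a unique
global strong solution for data of any size. For such data only weak solutions
were known to exist globally. The main step shows that near any point the
polymer stress is close to a linear viscous stress at all but a bounded number
of the dangerous dyadic scales.
\end{abstract}

\tableofcontents

\section{Introduction}
This paper is concerned with the FENE dumbbell model with centre-of-mass
diffusion \cite{Bird,BS11}:
\begin{equation}\label{sys}
\left\{
\begin{array}{l}
\partial_tu+(u\cdot\nabla)u-\nu\Delta u+\nabla P=\dv\tau,\qquad \dv u=0,\\[1ex]
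\partial_t\psi+(u\cdot\nabla)\psi-\mu\Delta\psi
 =\dv_R[-\nabla u\,R\psi+\nabla_R\psi+\nabla_R\cU\,\psi],\\[1ex]
\tau=\int_BR\otimes\nabla_R\cU\,\psi\,dR,\\[1ex]
u|_{t=0}=u_0,\qquad \psi|_{t=0}=\psi_0,\\[1ex]
(-\nabla u\,R\psi+\nabla_R\psi+\nabla_R\cU\,\psi)\cdot n=0
 \quad\text{on }\partial B .
\end{array}\right.
\end{equation}
Here $x\in\R^2$, $u(t,x)$ is the velocity, $(\nabla u)_{il}=\partial_lu_i$, and
$P$ is the pressure. A polymer molecule is described by its end-to-end vector
$R$, which lies in the unit disc $B$, and $\psi(t,x,R)\ge0$ is the density of
molecules. The spring potential is $\cU(R)=-k\log(1-|R|^2)$. The constants
$\nu>0$ and $\mu>0$ are the viscosity of the solvent and the centre-of-mass
diffusion coefficient. Operators without a subscript act on $x$.

The system has the equilibrium $(0,\psi_\infty)$, where
$\psi_\infty=e^{-\cU}/\int_Be^{-\cU}dR$. We write
\[
f=\psi/\psi_\infty,\quad g=f-1,\quad
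\cH=L^2(B;\psi_\infty dR),\quad \cV=H^1(B;\psi_\infty dR),\quad
L=\partial_t+u\cdot\nabla-\mu\Delta .
\]
The second equation of \eqref{sys} and the boundary condition are understood as
\begin{equation}\label{weak}
L\int_B\phi f\,\psi_\infty dR
=\int_B(\nabla u\,R\,f-\nabla_Rf)\cdot\nabla_R\phi\;\psi_\infty dR
\qquad\text{for all }\phi\in\cV .
\end{equation}

\begin{defi}
Let $s>1$. We call $(u,\psi)$ a strong solution on $[0,T]$ if
\[
u\in C([0,T];H^s)\cap L^2(0,T;H^{s+1}),\qquad
g\in C([0,T];H^s(\cH))\cap L^2\big(0,T;H^{s+1}(\cH)\cap H^s(\cV)\big),
\]
the initial data are attained, \eqref{weak} holds, and the first line of
\eqref{sys} holds with $P=\Delta^{-1}\dv\dv(\tau-\mathrm{Id}-u\otimes u)$.
\end{defi}

We recall the earlier work, starting with $\mu=0$. Local solutions were
constructed by Renardy \cite{Ren} for more singular potentials, and by Jourdain,
Leli\`evre and Le Bris \cite{JLL} for Couette flows. Masmoudi \cite{M08} proved
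local well-posedness for all $k>0$, and global well-posedness near equilibrium.
Luo and Yin \cite{LY} carried this theory over to Besov spaces. For large planar
data, global strong solutions are known in the corotational model, where the
flow does not stretch the molecules \cite{LZZ,M08}. Global weak solutions of the
full model were obtained by Masmoudi \cite{M13}.

The term $\mu\Delta\psi$ arises in the kinetic derivation of the model
\cite{BS07,DL}. For $\mu>0$ and $k>1$, Barrett and S\"uli \cite{BS11}
constructed global weak solutions in bounded domains of dimension two and three.
Strong solutions have been obtained locally in time by Breit and Mensah
\cite{BM}, for a compressible solvent, and near equilibrium by Yao and Yu
\cite{YY}, even when $\nu=0$. The results closest to ours concern other
diffusive models in the plane. Global regularity for large data was proved by
Constantin and Kliegl \cite{CK} for the Oldroyd-B system, and by La for dumbbells
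with $\cU=|R|^{2q}$ \cite{La1} and for rigid rods with viscous stress \cite{La2}.
In these models the stress is expressed through polynomial moments of $\psi$.

To our knowledge, the same question for the FENE potential has remained open. We
answer it for $k>1$, the range considered in \cite{BS11}. The difficulty is that
nearly taut molecules produce a stress as large as $\nabla u$ itself, a
phenomenon familiar in rheology \cite{RH}. This stress switches on and off
according to the history of each molecule. So at small scales \eqref{sys} behaves
like a quasilinear parabolic system with hysteresis, for which the free energy
is only a critical quantity.

Our local energy inequality resembles the mechanism of \cite{LY}, which builds on \cite{M08}. There one
localizes in $x$ at a dyadic scale, estimates the Fokker--Planck equation fibre
by fibre, and charges the singular stress to the dissipation in $R$ at the same
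scale by a Hardy-type inequality. In \cite{LY} this closes for short times or
small data. We work on parabolic cylinders, use the fibrewise estimate of \cite{LY} in the last step, and
replace smallness by the following argument.

Fix a point, and let $\delta$ be the strain that a molecule accumulates in the
cylinder of radius $r$ attached to that point. The scale $r$ is dangerous when
$\delta\gg r$, that is, when the flow dominates the thermal motion. Molecules at
distance much more than $\delta$ from $\partial B$ remain slack, and those at
distance much less than $\delta$ act as rigid rods. Only the layer at distance
comparable to $\delta$ causes hysteresis. Since $\nabla u$ has small averages on
large discs, a molecule in this layer has a definite chance of reaching the given
point along a Brownian path on which it is hardly stretched. Hence, if the layer
is almost empty at the point, it is almost empty in the whole cylinder. The
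stress law is then linear, and a Liouville theorem improves the decay. Finally,
the mass at the point is bounded, so only boundedly many layers can fail to be
almost empty.

Several tools are borrowed: the free energy \cite{JLLO,M13}, the stochastic
description of dumbbells \cite{JLL}, local energy inequalities with weighted
means \cite{GS}, regularity by compactness as in \cite{Lin}, the use of
Girsanov's theorem for Harnack-type estimates \cite{ATW}, and Kato-class bounds
\cite{AS}.

Section 2 states the results and Section 3 collects elementary lemmas. Section 4
contains the local theory and the basic a priori estimates. Section 5 gives the
local energy inequality and a first decay estimate. Section 6 identifies the
stress at small scales. Global existence is proved in Section 7.

\section{Notations and main results}
We write $\|\cdot\|_s$ for the norms of $H^s(\R^2)$ and $H^s(\R^2;\cH)$, and
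$\|\cdot\|_\infty$ for those of $L^\infty(\R^2)$ and $L^\infty(\R^2;\cH)$. The
condition $g\in H^s(\cH)$ reads $\psi-\psi_\infty\in B^s_{2,2}(\mathcal L^2)$ in
the notation of \cite{LY}. Discs in the space variable are denoted by $B_r(x)$,
and $B_r=B_r(0)$. The homogeneous dyadic blocks are denoted by $\dot\Delta_l$
\cite{BCD}. We set
\[
z=z(R)=1-|R|^2,\qquad \av{\phi}(t,x)=\int_B\phi(R)\psi(t,x,R)\,dR,\qquad
\cA=\Delta_R-\nabla_R\cU\cdot\nabla_R .
\]
Thus $\tau=2k\av{z^{-1}R\otimes R}$, and $\tau=\mathrm{Id}$ at equilibrium.

The first theorem is a routine variant of the local theory in \cite{M08,LY}. We
include it for the sake of its blow-up criterion. The second is the main result.

\begin{theo}\label{local}
Let $k>1$, $\nu>0$, $\mu>0$ and $s>1$. Let $u_0\in H^s(\R^2)$ be divergence
free, and let $\psi_0\ge0$ satisfy $\psi_0/\psi_\infty-1\in H^s(\R^2;\cH)$. Then
\eqref{sys} has a unique maximal strong solution, defined on an interval
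$[0,T^*)$. It satisfies $\psi\ge0$ and $(u,g)\in C((0,T^*);H^n\times H^n(\cH))$
for every $n$. If $T^*<\infty$, then $\sup_{t<T^*}\|f(t)\|_\infty=\infty$.
\end{theo}

\begin{theo}\label{main}
Under the assumptions of Theorem \ref{local}, $T^*=\infty$.
\end{theo}

\begin{rema}
There is no smallness condition on the data or on the coefficients. A positive
constant in front of $\dv\tau$ can be removed by rescaling $x$ and $u$, so any
polymer concentration is allowed. The proof uses compactness and gives no
explicit growth rate. It does not cover $\mu=0$, $k\le1$, or domains with
boundary.
\end{rema}

\section{Preliminaries}
We always assume $k>1$, so that $\int_Bz^{-2}\psi_\infty dR<\infty$.

\begin{lemm}[\cite{M08,M13}]\label{hardy}
For all $h\in\cV$ one has $\int_Bz^{-2}h^2\psi_\infty dR\le C\|h\|_\cV^2$.
\end{lemm}

By this lemma and the Cauchy--Schwarz inequality, for $\psi\ge0$,
\begin{equation}\label{tau}
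\begin{gathered}
\av{z^{-1}}\le C\|f\|_\cH,\qquad |\tau-\mathrm{Id}|\le C\|g\|_\cH,\qquad
\av{z^{-2}}\le C\|f\|_\cV,\\
|\tau|^2\le C\av1\av{z^{-2}},\qquad
\av{z^{-2}}\le C\av1+C\int_B|\nabla_R\sqrt f|^2\psi_\infty dR .
\end{gathered}
\end{equation}

\begin{lemm}\label{moment}
Let $(u,\psi)$ be a strong solution with $\psi\ge0$. If $\phi\in C^2(B)$ satisfies
$|\nabla_R\phi|\le Cz^{-1}$ and $|\nabla_R^2\phi|\le Cz^{-2}$, then
\begin{equation}\label{mom}
L\av\phi=\av{\nabla u\,R\cdot\nabla_R\phi+\cA\phi}.
\end{equation}
For $\phi=\Phi(z)$ we have $\nabla_R\phi=-2\Phi'R$ and
$\cA\phi=4(1-z)(\Phi''+kz^{-1}\Phi')-4\Phi'$.
\end{lemm}
\begin{proof}
We have $\phi\in\cV$. Integrate by parts in \eqref{weak} with a cut-off that
vanishes for $z\le\eps$ and equals one for $z\ge2\eps$. The error is at most
$C\av{z^{-2}\one_{z<2\eps}}$, which tends to zero by \eqref{tau}. The last two
formulas are direct computations.
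\end{proof}

\begin{lemm}\label{gauss}
Let $0<2p<\alpha\le\alpha'$ and $c>0$. Suppose that $G\ge0$ on $(0,S)\times\R^2$
and $\int_0^{\min(\rho^2,S)}\int_{B_\rho}G\le A(\rho^\alpha+\rho^{\alpha'})$ for
all $\rho>0$. Then
\[
\int_0^S\!\!\int_{\R^2}\sigma^{-p}e^{-c|y|^2/\sigma}G(\sigma,y)\,dy\,d\sigma
\le CA\big(S^{\alpha/2-p}+S^{\alpha'/2-p}\big).
\]
\end{lemm}
\begin{proof}
Splitting $\R^2$ into dyadic annuli, we see that the slab
$\rho^2/4<\sigma\le\rho^2$ contributes at most
$CA\rho^{-2p}(\rho^\alpha+\rho^{\alpha'})$. Sum over $\rho=2^{-n}\sqrt S$, $n\ge0$.
\end{proof}

\section{Local well-posedness and a priori estimates}
\subsection{Proof of Theorem \ref{local}}
We use the product law
$\|vh\|_s\le C(\|v\|_\infty\|h\|_s+\|v\|_s\|h\|_\infty)$, in which $h$ may be
$\cH$-valued (\cite[Lemma 3.15]{LY} with $p=r=2$). The $H^s$ energy estimates for
the two equations are
\begin{align}
\tfrac d{dt}\|g\|_s^2+\mu\|\nabla g\|_s^2+\|\nabla_Rg\|_s^2
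&\le C\|u\|_{W^{1,\infty}}^2\|g\|_s^2+C(1+\|g\|_\infty^2)\|u\|_{s+1}^2,
\label{gs}\\
\tfrac d{dt}\|u\|_s^2+\nu\|\nabla u\|_s^2
&\le C\|u\|_\infty^2\|u\|_s^2+C\|g\|_s^2.\label{us}
\end{align}

\emph{Existence and uniqueness.} Let $T\le1$ and
$X_T=C([0,T];H^s)\cap L^2(0,T;H^{s+1})$. Take a divergence free $\tilde u$ with
$\|\tilde u\|_{X_T}\le K$. Since $H^s\subset L^\infty$, Galerkin's method and
\eqref{gs} solve the linear equation \eqref{weak} with velocity $\tilde u$. The
solution $g$ is bounded in $C([0,T];H^s(\cH))$ in terms of $K$ and $\|g_0\|_s$.
The same estimate for differences shows that it is a Lipschitz function of
$\tilde u$ on this ball. Let $u$ solve the Stokes system with datum $u_0$ and
force $\dv(\tau-\tilde u\otimes\tilde u)$. Then
\[
\|u-e^{\nu t\Delta}u_0\|_{X_T}
\le C\|\tau-\mathrm{Id}-\tilde u\otimes\tilde u\|_{L^2(0,T;H^s)}
\le C(K,\|g_0\|_s)\,T^{1/2},
\]
and likewise for differences. So $\tilde u\mapsto u$ is a contraction for
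suitable $K$ and $T$ that depend only on the norm of the data. Testing with the
negative part of $f$ gives $\psi\ge0$.

\emph{Smoothness.} Add a large multiple of \eqref{us} to \eqref{gs}. It follows
that every norm of order greater than one stays finite as long as
\begin{equation}\label{cont}
\sup_t\|g\|_\infty+\int\|u\|^2_{W^{1,\infty}}dt<\infty .
\end{equation}
This holds on compact subintervals of $[0,T^*)$. The solution lies in
$H^{s+1}\times H^{s+1}(\cH)$ for almost every $t$, so by induction it is smooth
in $x$ for $t>0$.

\emph{Blow-up criterion.} Suppose that $T^*<\infty$ and that $\|f\|_\infty$ is
bounded. We work on $[T^*/2,T^*)$. The $L^2$ estimates
\[
\tfrac d{dt}\|u\|_0^2+\nu\|\nabla u\|_0^2\le C\|g\|_0^2,\qquad
\tfrac d{dt}\|g\|_0^2+\mu\|\nabla g\|_0^2\le C\|\nabla u\|_0^2
\]
give $\nabla g\in L^2_tL^2_x(\cH)$. The vorticity equation then gives
$u\in L^\infty_tH^1\cap L^2_tH^2$. Next, by Ladyzhenskaya's inequality,
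\begin{align*}
\tfrac d{dt}\|\nabla g\|_0^2+2\mu\|\Delta g\|_0^2
&\le C\big(\|\Delta u\|_0^2+\|\nabla g\|_0^2
 +\|\nabla u\|_{L^4}^2\|\nabla g\|_{L^4(\cH)}^2\big)\\
&\le\mu\|\Delta g\|_0^2+C\|\Delta u\|_0^2
 +C(1+\|\nabla u\|_0^2\|\Delta u\|_0^2)\|\nabla g\|_0^2 .
\end{align*}
Hence $g\in L^2_tH^2(\cH)$, and \eqref{us} with $s=2$ yields $u\in L^2_tH^3$. So
\eqref{cont} holds up to $T^*$ and the solution can be continued, a
contradiction. \qed

\medskip
\noindent\textbf{Standing assumptions.} From now on we suppose that
$T:=T^*<\infty$. Restarting at a positive time, we may assume that the solution
is smooth in $x$ on $[0,T']$ for each $T'<T$. Constants may depend on $T$ and on
the solution, but never on the points and radii under consideration. The Sobolev
index plays no further role, and $s$ will denote a rescaled time.

\subsection{The free energy}
\begin{lemm}\label{free}
There is $K_0$ such that $0\le\av1\le K_0$ on $[0,T)\times\R^2$. Moreover,
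\[
\sup_{t<T}\|u\|_0^2+\int_0^T\|\nabla u\|_0^2\,dt
+\int_0^T\!\!\int_{\R^2\times B}|\nabla_R\sqrt f|^2\psi_\infty\,dR\,dx\,dt<\infty .
\]
\end{lemm}
\begin{proof}
The first claim follows from $L\av1=0$. For the second, let
\[
\beta_\eps(f)=(f+\eps)\log\frac{f+\eps}{1+\eps}-f+1\in[0,g^2],\qquad
\gamma_\eps(f)=\int_1^f\frac{y\,dy}{y+\eps}.
\]
Test the equation with $\beta_\eps'(f)$, which is a Lipschitz function of $g$
vanishing at $g=0$. Since $\dv u=0$,
\begin{align*}
\frac d{dt}\iint\beta_\eps(f)\psi_\infty
+\iint\frac{|\nabla_Rf|^2}{f+\eps}\psi_\infty
&\le\iint\nabla u\,R\cdot\nabla_R\gamma_\eps(f)\,\psi_\infty\\
&=\iint\nabla u\,R\cdot\nabla_R\cU\,\gamma_\eps(f)\,\psi_\infty .
\end{align*}
As $|\gamma_\eps(f)|\le|g|$, the last term tends to
$\int\nabla u:(\tau-\mathrm{Id})\,dx$ when $\eps\to0$. This cancels the work of
the stress in the energy identity for $u$.
\end{proof}

\subsection{The linear problem along particle paths}
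Fix $0\le t_1<t_0<T$ and $x_0\in\R^2$. Let $W$ and $Z$ be independent planar
Brownian motions with $W_0=0$ and $Z_{t_1}=0$. Define the backward path $X_t$,
$t_1\le t\le t_0$, by
\[
X_{t_0-\sigma}=x_0-\int_0^\sigma u(t_0-\sigma',X_{t_0-\sigma'})\,d\sigma'
+\sqrt{2\mu}\,W_\sigma ,
\]
and put $\kappa_t=\nabla u(t,X_t)$. Given $X$ and $R\in B$, let
\[
dR_t=(\kappa_tR_t-\nabla_R\cU(R_t))\,dt+\sqrt2\,dZ_t,\qquad R_{t_1}=R .
\]
Because $k>1$, the function $(\cA+\kappa_tR\cdot\nabla_R)\cU$ is bounded above, so
$R_t$ never reaches $\partial B$. We write $\EE_Z$ and $\PP_Z$ for expectation and
probability in $Z$, with $X$ and $R$ fixed.

\begin{lemm}\label{path}
\emph{(i)} For every bounded Borel function $\phi$,
\[
\av\phi(t_0,x_0)=\EE\int_B\EE_Z[\phi(R_{t_0})]\,\psi(t_1,X_{t_1},R)\,dR .
\]
\emph{(ii)} There is a random variable $M$ with $\EE_ZM^2\le8(t_0-t_1)$ such that
\[
z(R_{t_0})\ge z(R)-2\int_{t_1}^{t_0}R_t\cdot\kappa_tR_t\,dt-4(t_0-t_1)-M .
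\]
\emph{(iii)} If $\widetilde R_t=\widetilde R+\sqrt2Z_t$ stays in $B$ on $[t_1,t_0]$,
then
\[
\sup_t|R_t-\widetilde R_t|\le|R-\widetilde R|
+\int_{t_1}^{t_0}\Big(|\kappa_t|+\frac{2k}{z(\widetilde R_t)}\Big)dt .
\]
\end{lemm}
\begin{proof}
(i) It suffices to treat $\phi\in C_c^\infty(B)$. Given $X$, let $\phi_t$ be the
variational solution in $\cV\subset\cH\subset\cV'$ of
\[
-\partial_t\phi_t=\cA\phi_t+\kappa_tR\cdot\nabla_R\phi_t,\qquad\phi_{t_0}=\phi .
\]
It is bounded, by the weak maximum principle, and classical inside $B$. So It\^o's
formula and bounded convergence give $\phi_{t_1}(R)=\EE_Z\phi(R_{t_0})$. The
process $\sigma\mapsto\phi_{t_0-\sigma}$ is adapted to $W$. We may therefore
apply It\^o's formula in the triple $\cV\subset\cH\subset\cV'$ \cite{KR} to
\[
\sigma\mapsto\int_B\phi_{t_0-\sigma}(R)\,\psi(t_0-\sigma,X_{t_0-\sigma},R)\,dR .
\]
The drift vanishes by \eqref{weak}, and the stochastic integral has a bounded
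integrand. Taking expectations gives (i).

(ii) This is It\^o's formula for $z(R_t)$, with $M=2\sqrt2\int R_t\cdot dZ_t$ and
with the nonnegative drift $4k|R_t|^2/z(R_t)$ discarded.

(iii) The noise cancels in $R_t-\widetilde R_t$. Since $\cU$ is convex,
$\frac d{dt}|R_t-\widetilde R_t|\le|\kappa_t|+|\nabla_R\cU(\widetilde R_t)|$.
\end{proof}

\section{Estimates at one scale}
Let $r_0=\min\{1,\sqrt{T/2}\}$. A \emph{centre} is a point $(t_0,x_0)$ with
$T/2\le t_0<T$. For a centre and $r>0$, set
$Q_r=\big((t_0-r^2,t_0)\cap(0,T)\big)\times B_r(x_0)$ and
\[
E(r)=\iint_{Q_r}\big(|\nabla u|^2+\av{z^{-2}}\big)\,dx\,dt,\qquad
D(r)=\sup_{\rho\ge r}\Big(\frac r\rho\Big)^{3/2}E(\rho)^{1/2}.
\]
By \eqref{tau} and Lemma \ref{free}, $E(r)\le C(1+r^2)$. Hence $D(r_0)\le C$ for
all centres. For $0<\theta\le1\le\rho$, the definition gives
\begin{equation}\label{Dmon}
D(\theta r)\le\max\{\theta^{3/2}D(r),E(r)^{1/2}\}\le D(r),\qquad
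D(\rho r)\le\rho^{3/2}D(r).
\end{equation}

For $0\le a<1$ we consider the condition
\begin{equation}\tag{$H_a$}
\av{(z+\zeta)^{-2}}\le C\zeta^{a-2}
\quad\text{on }[0,T)\times\R^2,\text{ for all }0<\zeta\le1,
\end{equation}
and we put $\gamma=4/(4-a)\in[1,4/3)$. The condition $(H_0)$ always holds. In
this section and the next, $a$ is any exponent for which $(H_a)$ holds.

Given a centre, $r\le r_0$ and $\delta\ge\max\{D(r),r^\gamma\}$, we use the
variables $s=(t-t_0)/r^2$, $y=(x-x_0)/r$ and the functions
\[
b=ru,\qquad v=\frac r\delta u,\qquad\Sigma=\frac{r^2}\delta\tau,\qquad
e=\frac{r^4}{\delta^2}\av{z^{-2}} .
\]
In these variables, with a rescaled pressure $q$,
\begin{equation}\label{resc}
\partial_sv+b\cdot\nabla v-\nu\Delta v+\nabla q=\dv\Sigma,\qquad
L':=r^2L=\partial_s+b\cdot\nabla-\mu\Delta .
\end{equation}
Let $\cQ_\rho=(-\rho^2,0)\times B_\rho$; times with $t<0$ are always left out.
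Then $\iint_{\cQ_\rho}(|\nabla v|^2+e)=\delta^{-2}E(\rho r)$, and so
\begin{equation}\label{bounds}
\iint_{\cQ_\rho}\big(|\nabla v|^2+e+|\Sigma|^2\big)\le C\rho^3\quad(\rho\ge1),
\qquad\sup_s\|b(s)\|_{L^2(\R^2)}\le C .
\end{equation}

\subsection{The local energy inequality}
Fix $\chi\in C_c^\infty(B_1)$ with $\chi=1$ on $B_{1/2}$, and set
$w=v-\int\chi^2v\,dy/\int\chi^2dy$.

\begin{lemm}\label{cacc}
The function $w$ is bounded in $L^2(-1,0;H^1(B_1))$, and $\partial_sw$ is bounded
in $L^2(-1,0;W^{-1,3/2}(B_1))$, uniformly in the centre, $r$ and $\delta$.
Moreover,
\begin{equation}\label{cac}
\sup_{-1/4\le s\le0}\|w(s)\|_{L^2(B_{1/2})}^2+\frac{E(r/2)}{\delta^2}
\le C\Big(\|w\|_{L^2(\cQ_1)}^{1/2}+\frac{r^\gamma}\delta\Big).
\end{equation}
\end{lemm}
\begin{proof}
\emph{The pressure.} We have $b\cdot\nabla v=\dv(w\otimes b)$, and by the
Sobolev--Poincar\'e inequality
\[
\|w\otimes b\|_{L^{3/2}(B_4)}\le\|b\|_{L^2}\|w\|_{L^6(B_4)}
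\le C\|\nabla v\|_{L^2(B_4)} .
\]
Take $\chi_1\in C_c^\infty(B_4)$ equal to one on $B_2$, and write $q=q_1+q_2$ with
$q_1=\Delta^{-1}\dv\dv(\chi_1(\Sigma-w\otimes b))$. By the Calder\'on--Zygmund
theorem, $q_1$ is bounded in $L^2(-1,0;L^{3/2})$. Constant tensors do not
contribute to $\nabla q$, so
\[
\nabla q_2=\nabla\Delta^{-1}\dv\dv\big((1-\chi_1)\Sigma\big)
-\nabla\Delta^{-1}\dv\big((1-\chi_1)b\cdot\nabla v-(b\cdot\nabla\chi_1)w\big).
\]
The two kernels are $O(|y|^{-3})$ and $O(|y|^{-2})$. Therefore
\[
\|\nabla q_2\|_{L^\infty(B_1)}\le C\sum_{n\ge2}4^{-n}
\big(\|\Sigma\|_{L^2(B_{2^n})}+\|\nabla v\|_{L^2(B_{2^n})}\big),
\]
which is bounded in $L^2(-1,0)$ by \eqref{bounds}. After subtracting a function of
time, $q$ is thus bounded in $L^2(-1,0;L^{3/2}(B_1))$. The bounds on $w$ and
$\partial_sw$ now follow from \eqref{resc} and \eqref{bounds}.

\emph{The polymers.} Let $\zeta=r^\gamma$ and $\Phi(z)=k\log(1+\zeta/z)$, so that
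$\Phi'=-k/z+k/(z+\zeta)$. By Lemma \ref{moment},
\begin{gather*}
\cA\Phi\le-\frac{4k(k-1)}{z^2}+\frac C{z(z+\zeta)}
\le-\frac{2k(k-1)}{z^2}+\frac C{(z+\zeta)^2},\\
\av{\nabla u\,R\cdot\nabla_R\Phi}
=\tau:\nabla u-2k\Big\langle\frac{R\cdot\nabla u\,R}{z+\zeta}\Big\rangle
\le\tau:\nabla u+\frac\nu2|\nabla u|^2+C\av{(z+\zeta)^{-2}} .
\end{gather*}
Put $h=r^2\delta^{-2}\av\Phi$. We use $(H_a)$, the identity
$r^4\zeta^{a-2}=\zeta^2$, and the bound $\Phi\le k\zeta/z$. They give
\begin{equation}\label{heq}
L'h+2k(k-1)e\le\Sigma:\nabla v+\frac\nu2|\nabla v|^2+C\frac{\zeta^2}{\delta^2},
\qquad0\le h\le C\frac\zeta\delta\,e^{1/2}.
\end{equation}

\emph{The fluid.} Test \eqref{resc} with $\chi^2w$. Since $\int\chi^2w\,dy=0$,
\begin{multline*}
\frac12\frac d{ds}\int\chi^2|w|^2+\int\chi^2\big(\nu|\nabla v|^2+\Sigma:\nabla v\big)\\
=\int\Big(\frac12|w|^2b+qw\Big)\cdot\nabla\chi^2
-\int(\nu\nabla v+\Sigma):(w\otimes\nabla\chi^2).
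\end{multline*}
Add \eqref{heq}, tested with $\chi^2$. The terms $\Sigma:\nabla v$ cancel. Multiply
by a cut-off in time that vanishes at $s=-1$ and equals one on $[-1/4,0]$, and
integrate. The errors containing $h$ are at most
$C\|h\|_{L^2(\cQ_1)}\le C\zeta/\delta$. The errors containing $w$ are at most
$C\|w\|_{L^2(-1,0;L^4(B_1))}$, by the bounds already obtained. Ladyzhenskaya's
inequality bounds this by $C\|w\|_{L^2(\cQ_1)}^{1/2}$. Since $\zeta\le\delta$, we
get \eqref{cac}.
\end{proof}

In particular, for every centre, $r\le r_0$ and $t_0-r^2/4\le t\le t_0$,
\begin{equation}\label{osc}
\inf_{c\in\R^2}\|u(t)-c\|_{L^2(B_{r/2}(x_0))}\le C(D(r)+r^\gamma).
\end{equation}

\subsection{A first decay estimate}
A \emph{blow-up sequence} consists of centres $(t_j,x_j)$ and radii $r_j\le r_0$
such that $\delta_j:=D(r_j)$ satisfies $\delta_j/r_j^\gamma\to\infty$. Here and
below, $D$ and $E$ are taken at the centre $(t_j,x_j)$. Necessarily $r_j\to0$. The
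functions rescaled with $r_j$ and $\delta_j$ carry the index $j$.

\begin{lemm}\label{comp}
If $\nabla v_j\rightharpoonup0$ in $L^2(\cQ_{2\rho})$ along a blow-up sequence, for
some $\rho>0$, then $\delta_j^{-2}E(\rho r_j)\to0$.
\end{lemm}
\begin{proof}
For large $j$, apply Lemma \ref{cacc} with $r=2\rho r_j$ and
$\delta=\max\{1,2\rho\}^{3/2}\delta_j$. By the Aubin--Lions lemma, the
corresponding functions $w$ are relatively compact in $L^2(\cQ_1)$. Any limit has
zero gradient and zero weighted mean, so it vanishes. Now use \eqref{cac}.
\end{proof}

\begin{prop}\label{first}
There is $\eta\in(0,1)$ such that, for all centres, $r\le r_0$ and $\theta\le1$,
\begin{equation}\label{dec}
D(\theta r)\le C\theta^\eta(D(r)+r).
\end{equation}
Moreover, for all $t\in[0,T)$, $x\in\R^2$ and $\rho>0$,
\begin{equation}\label{umor}
\|u(t)\|_{L^2(B_\rho(x))}\le C\rho^\eta .
\end{equation}
\end{prop}
\begin{proof}
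Take $a=0$. We claim that there is an integer $N\ge2$ such that $D(r)\ge Nr$
implies $D(r/N)\le(1-1/N)D(r)$. If not, there is a blow-up sequence and there are
numbers $\rho_j\ge1/j$ with
\[
(j\rho_j)^{-3/2}E(\rho_jr_j)^{1/2}>(1-1/j)\delta_j .
\]
If $\rho_j\ge1$, the left side is at most $j^{-3/2}\delta_j$, which is impossible.
So $\rho_j<1$ and $E(\rho_jr_j)\le E(r_j)\le\delta_j^2$. It follows that
$j\rho_j\to1$ and $\delta_j^{-2}E(\rho_jr_j)\to1$. Thus the integral of
$|\nabla v_j|^2$ over $\cQ_1\setminus\cQ_{\rho_j}$ tends to zero, and
$\nabla v_j\rightharpoonup0$ in $L^2(\cQ_1)$. Lemma \ref{comp} gives
$\delta_j^{-2}E(r_j/2)\to0$, a contradiction.

By the claim and \eqref{Dmon}, $D(r/N)\le(1-1/N)D(r)+Nr$ for all $r\le r_0$.
Iteration gives \eqref{dec}, and in particular $D(r)\le Cr^\eta$.

Let $t\ge T/2$ and $\rho\le r_0/4$. By \eqref{osc}, the means of $u(t)$ on
$B_\rho(x)$ and $B_{2\rho}(x)$ differ by at most $C\rho^{\eta-1}$. Summing over
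dyadic radii, the mean on $B_\rho(x)$ is $O(\rho^{\eta-1})$, and \eqref{umor}
follows. For $\rho>r_0/4$ we use Lemma \ref{free}. For $t\le T/2$ we use that $u$
is bounded.
\end{proof}

\section{The stress at small scales}
Along any blow-up sequence, Proposition \ref{first} gives
\begin{equation}\label{small}
\delta_j\to0,\qquad\sup_s\|b_j(s)\|_{L^2(B_\rho)}\le C(\rho r_j)^\eta .
\end{equation}
We also have
\begin{equation}\label{grow}
\inf_c\|v_j(s)-c\|_{L^2(B_\rho)}\le C\rho^{3/2}\qquad(\rho\ge1,\ -\rho^2\le s\le0).
\end{equation}
If $2\rho r_j\le r_0$, this follows from \eqref{osc} and \eqref{Dmon}. Otherwise it
follows from $\|v_j(s)\|_{L^2}\le C/\delta_j\le Cr_j^{-\gamma}\le C\rho^\gamma$.

Fix a smooth even probability density $\varpi$ supported in $B_1$, and let
$\varpi_\ell=\ell^{-2}\varpi(\cdot/\ell)$. Integration by parts gives
\begin{equation}\label{mean}
|\nabla v_j(s)*\varpi_\ell(y)|\le C\ell^{-2}\inf_c\|v_j(s)-c\|_{L^2(B_\rho)}
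\qquad\text{if }|y|+\ell\le\rho .
\end{equation}

\subsection{A linear stress law improves the decay}
\begin{lemm}\label{liou}
Let $A$ be a constant linear map on $2\times2$ matrices with $AG:G\ge0$ for all
$G$. Suppose that $\Sigma_j-A\nabla v_j\to0$ in
$\mathcal D'((-\infty,0)\times\R^2)$ along a blow-up sequence. Then
$D(r_j/2)\le2^{-3/2}\delta_j$ for large $j$.
\end{lemm}
\begin{proof}
Let $G$ be the weak limit of a subsequence of $\nabla v_j$ in every
$L^2(\cQ_\rho)$. It is trace free, its rows are curl free, and
$\iint_{\cQ_\rho}|G|^2\le C\rho^3$ for $\rho\ge1$. By \eqref{small},
$b_j\cdot\nabla v_j\to0$ in $L^1_{\rm loc}$. So $\omega=G_{21}-G_{12}$ satisfies
\[
\partial_s\omega-\nu\Delta\omega=\curl\dv(AG).
\]
On each dyadic block, $G$ is recovered from $\omega$ by the Biot--Savart law. Hence
$\partial_s\dot\Delta_l\omega+m(-i\nabla)\dot\Delta_l\omega=0$, where
\[
m(\xi)=\nu|\xi|^2+|\xi|^{-2}A(\xi^\perp\otimes\xi):(\xi^\perp\otimes\xi)\ge\nu|\xi|^2 .
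\]
Consequently $\dot\Delta_l\omega(s)=K_{s-s'}*\dot\Delta_l\omega(s')$ for $s'<s$,
with $|K_t(y)|\le C_{l,n}e^{-c_lt}(1+|y|)^{-n}$ for every $n$ and some $c_l>0$.
Average over $s'\in(-2S,-S)$ and let $S\to\infty$. Since $G$ grows polynomially,
we find $\dot\Delta_l\omega=0$. So $\dot\Delta_lG=0$ for all $l$, and $G(s,\cdot)$
is a polynomial for almost every $s$.

By \eqref{grow} and \eqref{mean}, $|G(s)*\varpi_\rho|\le C\rho^{-1/2}$ on $B_\rho$
for large integers $\rho$. This forces the polynomial to vanish. Thus
$\nabla v_j\rightharpoonup0$ in $L^2(\cQ_2)$ along the whole sequence. Lemma
\ref{comp} gives $\delta_j^{-2}E(r_j)\to0$, and \eqref{Dmon} concludes the proof.
\end{proof}

\subsection{The transition layer}
The next lemma is the heart of the proof.

\begin{lemm}\label{layer}
Take $a=0$. Suppose that a blow-up sequence satisfies
\begin{equation}\label{empty}
\av{\one_{\delta_j/j<z<j\delta_j}}(t_j,x_j)\to0 .
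\end{equation}
Then for each $\eps\in(0,1)$ the rescaled functions
$m_j=\av{\one_{\eps\delta_j<z<\delta_j/\eps}}$ tend to zero in $L^p(\cQ_\rho)$, for
all finite $p$ and $\rho$.
\end{lemm}
\begin{proof}
Since $0\le m_j\le K_0$, it is enough to prove that, for each fixed $S>0$,
\begin{equation}\label{goal}
\EE\,m_j(-S,\sqrt{2\mu}\,W_S)\to0 .
\end{equation}
Constants may depend on $S$ and $\eps$, and $j$ is large. We often write $r,\delta$
for $r_j,\delta_j$, and we recall that $r\ll\delta\ll1$. By \eqref{bounds},
\eqref{osc}, \eqref{dec} and \eqref{grow}, for all $\rho>0$ and $-\rho^2\le s\le0$,
\begin{equation}\label{two}
\iint_{\cQ_\rho}|\nabla v_j|^2\le C(\rho^{2\eta}+\rho^3),\qquad
\inf_c\|v_j(s)-c\|_{L^2(B_\rho)}\le C(\rho^\eta+\rho^{3/2}).
\end{equation}
For a continuous path $Y:[0,S]\to\R^2$ and a number $K\ge1$, define
\begin{gather*}
I(Y)=\int_0^S\nabla v_j(-\sigma,Y_\sigma)\,d\sigma,\qquad
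J(Y)=\int_0^S|\nabla v_j(-\sigma,Y_\sigma)|\,d\sigma,\\
F_j(Y)=\one_{J(Y)\le K}\int_B\one_{\eps\delta<z<\delta/\eps}\,
\one_{R\cdot I(Y)R\le\eps/4}\,\psi(-S,Y_S,R)\,dR\in[0,K_0],
\end{gather*}
where $\psi$ is written in the rescaled variables.

\emph{Step 1: molecules that are not stretched remain in the layer.} Apply Lemma
\ref{path} at the centre $(t_0,x_0)=(t_j,x_j)$, with $t_0-t_1=Sr^2$. Let $\PP_j$ be
the law of the rescaled path $Y_\sigma=(X_{t_0-r^2\sigma}-x_0)/r$. It solves
\[
dY_\sigma=-b_j(-\sigma,Y_\sigma)\,d\sigma+\sqrt{2\mu}\,dW_\sigma,\qquad Y_0=0,
\]
and $\int\kappa_t\,dt=\delta I(Y)$, $\int|\kappa_t|\,dt=\delta J(Y)$.

Suppose that $Y$ and $R$ satisfy the three conditions in $F_j$. With
$\PP_Z$-probability $1-o(1)$, uniformly in $Y$ and $R$, we have
$\sup_t\sqrt2|Z_t|+|M|\le(r\delta)^{1/2}=o(\delta)$. On this event
$z(R+\sqrt2Z_t)\ge\eps\delta/2$ throughout. Part (iii) with $\widetilde R=R$ gives
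\[
\sup_t|R_t-R|\le K\delta+(r\delta)^{1/2}+Cr^2/\delta=K\delta+o(\delta).
\]
Hence $z(R_{t_0})\le(\eps^{-1}+3K)\delta$, and
$\int R_t\cdot\kappa_tR_t\,dt\le\eps\delta/4+CK^2\delta^2$. Part (ii) then gives
$z(R_{t_0})\ge\eps\delta/4$. By part (i) and \eqref{empty}, for each fixed $K$,
\begin{equation}\label{PF}
\tfrac12\,\EE_{\PP_j}F_j
\le\av{\one_{\eps\delta/4\le z\le(\eps^{-1}+3K)\delta}}(t_j,x_j)\to0 .
\end{equation}

\emph{Step 2: paths that make a long excursion.} Let $N\ge1$ and
$\ell(\sigma)=N\sigma(S-\sigma)$. Let $\xi$ be a random vector with density
$\varpi$, independent of $W$, and put
\[
Y^\xi_\sigma=\sqrt{2\mu}\,W_\sigma+\ell(\sigma)\xi .
\]
The endpoint $Y^\xi_S=\sqrt{2\mu}\,W_S$ does not depend on $\xi$. Since
$\ell(\sigma)\le C_N\sqrt\sigma$, the density of $Y^\xi_\sigma$ for fixed $\xi$ is
at most
\begin{equation}\label{dens}
C_N\,\sigma^{-1}e^{-|y|^2/(8\mu\sigma)} .
\end{equation}
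By Girsanov's theorem, the relative entropy of the law of $Y^\xi$, for fixed $\xi$,
with respect to $\PP_j$ is
\[
\frac1{4\mu}\,\EE_W\int_0^S|\ell'(\sigma)\xi+b_j(-\sigma,Y^\xi_\sigma)|^2d\sigma\le C_N .
\]
Here we used \eqref{small}, \eqref{dens} and Lemma \ref{gauss} with $p=1$,
$\alpha=\alpha'=2+2\eta$. The entropy inequality gives, for every $\lambda>0$,
\[
\EE F_j(Y^\xi)\le\lambda^{-1}\big(C_N+\log\EE_{\PP_j}e^{\lambda F_j}\big).
\]
The functions $F_j$ are uniformly bounded, so \eqref{PF} implies
\begin{equation}\label{QF}
\EE F_j(Y^\xi)\to0\qquad\text{for all fixed }N\text{ and }K .
\end{equation}
Next, the Cauchy--Schwarz inequality, \eqref{two}, \eqref{dens} and Lemma
\ref{gauss} with $p=\eta/2$ give
\begin{equation}\label{J2}
\EE J(Y^\xi)^2\le C\int_0^S\sigma^{1-\eta/2}\,
\EE|\nabla v_j(-\sigma,Y^\xi_\sigma)|^2d\sigma\le C_N .
\end{equation}

\emph{Step 3: the mean strain on these paths is small.} Averaging in $\xi$ alone,
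\[
\bar I:=\EE_\xi I(Y^\xi)
=\int_0^S\big(\nabla v_j(-\sigma)*\varpi_{\ell(\sigma)}\big)(\sqrt{2\mu}\,W_\sigma)\,d\sigma .
\]
We claim that $\EE|\bar I|\le o_N$, where $o_N$ is independent of $j$ and tends to
zero as $N\to\infty$. Let $\mathcal T_N=\{\sigma\in(0,S):\ell(\sigma)<\sqrt\sigma\}$.
On $\mathcal T_N$ the bound \eqref{dens} holds with a constant independent of $N$.
As in \eqref{J2}, this set contributes at most
\[
C\Big(\int_{\mathcal T_N}\sigma^{\eta/2-1}d\sigma\Big)^{1/2},
\]
which tends to zero. For $\sigma\notin\mathcal T_N$, use \eqref{mean} and
\eqref{two} with $\rho=\ell(\sigma)+\sqrt{2\mu}\,|W_\sigma|\ge\sqrt\sigma$. The
expected modulus of the integrand is then at most
\[
C\big(\ell(\sigma)^{\eta-2}+\ell(\sigma)^{-1/2}\big)
\le C\big(\sigma^{\eta/2-1}+\sigma^{-1/4}\big).
\]
The left side tends to zero for each $\sigma$, and the right side is integrable.
Dominated convergence proves the claim.

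\emph{Step 4: conclusion.} Let $\Theta\ge1$, and consider the event
\[
\mathcal G=\{W:\ |\bar I|\le\eps/8,\ \ \EE_\xi J(Y^\xi)^2\le\Theta\}.
\]
Its complement has probability at most $8o_N/\eps+C_N/\Theta$. For
$W\in\mathcal G$ and $R\in B$, write $V=\eps/4-R\cdot I(Y^\xi)R$. Then
\[
\eps/8\le\EE_\xi V\le\EE_\xi[V\one_{V\ge0}]\le(1+\Theta^{1/2})\,\PP_\xi(V\ge0)^{1/2}.
\]
So $\PP_\xi(V\ge0)\ge c:=(\eps/8)^2(1+\Theta^{1/2})^{-2}$. Choose
$K=(2\Theta/c)^{1/2}$, so that $\PP_\xi(J(Y^\xi)>K)\le c/2$. As the endpoint does
not depend on $\xi$, we obtain
\[
\EE_\xi F_j(Y^\xi)\ge\tfrac c2\,m_j(-S,\sqrt{2\mu}\,W_S)\qquad\text{on }\mathcal G .
\]
By \eqref{QF}, the upper limit of the expectation in \eqref{goal} is at most
$K_0(8o_N/\eps+C_N/\Theta)$. Let $\Theta\to\infty$ and then $N\to\infty$.
\end{proof}

\subsection{Good scales}
\begin{prop}\label{good}
There is $\Lambda\ge1$ with the following property. If a centre $(t_0,x_0)$ and a
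radius $r\le r_0$ satisfy
\[
D(r)\ge\Lambda r\qquad\text{and}\qquad
\av{\one_{D(r)/\Lambda<z<\Lambda D(r)}}(t_0,x_0)\le1/\Lambda,
\]
then $D(r/2)\le2^{-3/2}D(r)$.
\end{prop}
\begin{proof}
Otherwise, taking $\Lambda=j$, we find a blow-up sequence with $a=0$ that satisfies
\eqref{empty} and $D(r_j/2)>2^{-3/2}\delta_j$. We show that a subsequence satisfies
the hypothesis of Lemma \ref{liou}. The tensor $R^{\otimes4}$ acts on matrices by
$G\mapsto(R\cdot GR)R\otimes R$. In the rescaled variables \eqref{mom} reads
\begin{equation}\label{mom2}
L'\av\phi=\delta_j\av{\nabla v_j\,R\cdot\nabla_R\phi}+r_j^2\av{\cA\phi}.
\end{equation}
Fix a smooth function $\chi_0\ge0$ that equals one on $[0,1]$ and zero on
$[2,\infty)$.

\emph{The taut molecules.} Let $A_j=\av{\chi_0(z/\delta_j)R^{\otimes4}}$. These
tensors are nonnegative and uniformly bounded. By \eqref{mom2},
\[
|L'A_j|\le C|\nabla v_j|\big(\delta_j+\av{\one_{\delta_j\le z\le2\delta_j}}\big)
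+C\frac{r_j^2}{\delta_j^2}+C\delta_je_j^{1/2}.
\]
This tends to zero in $L^1_{\rm loc}$ by Lemma \ref{layer}. By \eqref{small},
$b_jA_j\to0$ in $L^1_{\rm loc}$ as well, and
\[
(\partial_s-\mu\Delta)A_j=L'A_j-\dv(b_jA_j).
\]
Multiply $A_j$ by a cut-off and use Duhamel's formula. The heat kernel and its
gradient are integrable over bounded time intervals. Hence a subsequence of $A_j$
converges strongly in $L^p_{\rm loc}$ for all $p<\infty$. The limit is a bounded
solution of the heat equation on $(-\infty,0)\times\R^2$. It is therefore a
constant tensor $A$, and $AG:G\ge0$ for all $G$.

\emph{The stress.} Let $\eps\in(0,1)$, $\Phi(z)=z\chi_0(z/(\eps\delta_j))$ and
$\phi=\Phi(z)R\otimes R$. Then $|\phi|\le C\eps\delta_j$, and Lemma \ref{moment}
gives
\begin{gather*}
\cA\phi=\frac{4k}zR\otimes R+O\Big(\frac1{\eps\delta_j}\Big),\\
\nabla v_j\,R\cdot\nabla_R\phi=-2\Phi'(z)R^{\otimes4}\nabla v_j+O(\delta_j|\nabla v_j|).
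\end{gather*}
Insert this in \eqref{mom2} and divide by $2\delta_j$. We get
\begin{equation}\label{law}
\Sigma_j=\av{\Phi'(z)R^{\otimes4}}\nabla v_j+L'\frac{\av\phi}{2\delta_j}
+O\Big(\delta_j|\nabla v_j|+\frac{r_j^2}{\eps\delta_j^2}\Big).
\end{equation}
The function $\Phi'(z)-\chi_0(z/\delta_j)$ is bounded and vanishes outside
$[\eps\delta_j,2\delta_j]$. By Lemma \ref{layer},
$\av{\Phi'(z)R^{\otimes4}}\to A$ in $L^2_{\rm loc}$. The last term of \eqref{law}
tends to zero in $L^2_{\rm loc}$. Pair \eqref{law} with a test function $\varphi$,
and move $L'$ onto $\varphi$. Since $|\av\phi|\le C\eps\delta_j$,
\[
\limsup_{j\to\infty}\Big|\iint(\Sigma_j-A\nabla v_j):\varphi\Big|\le C_\varphi\,\eps .
\]
Neither $A$ nor $C_\varphi$ depends on $\eps$. So Lemma \ref{liou} applies, and
we have a contradiction.
\end{proof}

\section{Global existence for large data}
\subsection{Counting the bad scales}
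\begin{prop}\label{lin}
For all centres and all $r\le r_0$ we have $D(r)\le Cr$.
\end{prop}
\begin{proof}
Fix a centre. Let $r_n=2^{-n}r_0$, $d_n=D(r_n)$ and
$\mathcal I_n=(d_n/\Lambda,\Lambda d_n)$. Call $n$ \emph{bad} if $d_n\ge\Lambda r_n$
and $\av{\one_{z\in\mathcal I_n}}(t_0,x_0)>1/\Lambda$.

Suppose that $n<n'$ are bad and that $\mathcal I_n$ meets $\mathcal I_{n'}$. Then
\eqref{dec} gives
\[
\Lambda^{-2}d_n\le d_{n'}\le C2^{-\eta(n'-n)}d_n .
\]
So $n'-n\le N_0$ for a fixed $N_0$. Each value of $z$ therefore lies in at most
$N_0+1$ of the bad intervals. Since $\av1\le K_0$, there are at most
$N_1=(N_0+1)\Lambda K_0$ bad indices.

We follow the ratio $d_n/r_n$. By \eqref{Dmon} it at most doubles at each step. By
Proposition \ref{good} it decreases whenever it is at least $\Lambda$ and $n$ is
not bad. Hence $d_n/r_n\le2^{N_1}\max\{2\Lambda,d_0/r_0\}$ for all $n$. This bound
is uniform in the centre.
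\end{proof}

The gradient $\nabla u$ is bounded for $t\le T/2$ and square integrable on
$(0,T)\times\R^2$. So Proposition \ref{lin} gives
\begin{equation}\label{L1}
\iint_{Q_\rho}|\nabla u|\le C\rho^3
\end{equation}
for all $\rho>0$ and for cylinders attached to any point of $(0,T)\times\R^2$.

\begin{lemm}\label{kato}
There is $r_*>0$ with the following property. Let $0\le t_1<t_0<T$ with
$t_0-t_1\le r^2\le r_*^2$, and let $\alpha>2$. Suppose that $h\ge0$ is bounded and
$Lh\le G$ on $[t_1,t_0]\times\R^2$. Suppose also that $G\ge0$ vanishes outside this
slab and that $\iint_{Q_\rho}G\le A\rho^\alpha$ for all cylinders attached to
points of the slab. Then
\[
\sup h\le2\sup_xh(t_1,x)+C_\alpha Ar^{\alpha-2}.
\]
\end{lemm}
\begin{proof}
Apply Duhamel's formula to $(\partial_t-\mu\Delta)h\le G-\dv(uh)$. By Lemma
\ref{gauss} with $p=1$, the term $G$ contributes at most $CAr^{\alpha-2}$. By
\eqref{umor}, $\iint_{Q_\rho}|u|\le C\rho^{3+\eta}$. So by Lemma \ref{gauss} with
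$p=3/2$, the drift contributes at most $Cr^\eta\sup h$. This is absorbed if $r_*$
is small.
\end{proof}

\subsection{The molecules do not concentrate at full extension}
\begin{prop}\label{mass}
The condition $(H_a)$ holds for some $a\in(0,1)$.
\end{prop}
\begin{proof}
For $\alpha\in(0,1)$, to be chosen later, let
\[
\mathcal N(r)=\sup_{[0,T)\times\R^2}\av{(1+z/r)^{-\alpha}}\le K_0 .
\]
Let $(t_0,x_0)$ be a centre and let $r$ be small. We use Lemma \ref{path} with
$t_1=t_0-r^2$, and we set $J=\int_{t_1}^{t_0}|\kappa_t|\,dt$. Then
$\EE J=h(t_0,x_0)$, where $Lh=|\nabla u|$ and $h(t_1)=0$. By \eqref{L1} and Lemma
\ref{kato}, $\EE J\le C_1r$. In particular $\PP(J\le2C_1r)\ge1/2$.

We first show that there is $c\in(0,1)$, independent of $R$, $r$ and the centre,
such that
\begin{equation}\label{escape}
\PP_Z\big(z(R_{t_0})\ge r\big)\ge c\qquad\text{whenever }J\le2C_1r .
\end{equation}
Let $K=2C_1+4k+2$, and assume $(K+1)r\le1$. Consider the event
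\[
\Big|\sqrt2Z_t+K\frac{t-t_1}rR\Big|\le\frac r2\qquad\text{for all }t\in[t_1,t_0].
\]
By Brownian scaling and the Cameron--Martin formula, its probability is bounded
below uniformly in $r$ and in $|R|\le1$. On this event the path
$\widetilde R_t=(1-r)R+\sqrt2Z_t$ satisfies $|\widetilde R_t|\le1-r/2$ and
$|\widetilde R_{t_0}|\le1-Kr$. Lemma \ref{path}(iii) gives
\[
z(R_{t_0})\ge1-|R_{t_0}|\ge Kr-(r+J+4kr)\ge r .
\]
This proves \eqref{escape}.

Write $z'=z(R_{t_0})$. By Lemma \ref{path}(ii), $z(R)\le z'+\Xi$, where
$\Xi=2J+4r^2+|M|$ and $\EE_Z\Xi\le2J+Cr$. Thus
$1+z(R)/r\le(1+z'/r)(1+\Xi/r)$. For $\theta\in(0,1)$, the quotient
$(1+z'/r)/(1+z'/(\theta r))$ is at most $1$, and it is at most $2\theta$ if
$z'\ge r$. Therefore
\[
\Big(1+\frac{z'}{\theta r}\Big)^{-\alpha}
\le\Big(1+\frac{z(R)}r\Big)^{-\alpha}\Big(1+\frac\Xi r\Big)^\alpha
\big(\one_{z'<r}+(2\theta)^\alpha\big).
\]
By H\"older's inequality and \eqref{escape}, the $\EE_Z$-expectation of the product
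of the last two factors is at most
\[
(C+2J/r)^\alpha\big[(1-c\one_{J\le2C_1r})^{1-\alpha}+(2\theta)^\alpha\big].
\]
This does not depend on $R$. We insert it in Lemma \ref{path}(i) and use H\"older's
inequality again:
\[
\av{(1+z/(\theta r))^{-\alpha}}(t_0,x_0)\le\lambda\,\mathcal N(r),\qquad
\lambda=C_2^\alpha\big[(1-c/2)^{1-\alpha}+(2\theta)^\alpha\big].
\]
The constant $C_2$ is independent of $\alpha$ and $\theta$. Choose first $\alpha$
and then $\theta$ so small that $\lambda<1$.

For $t_0\le T/2$ the left side is at most $Cr^\alpha$, because $\av{z^{-1}}$ is
bounded there. So $\mathcal N(\theta r)\le\max\{\lambda\mathcal N(r),Cr^\alpha\}$ for
small $r$. Iteration gives $\mathcal N(r)\le Cr^a$ for some $a\in(0,\alpha]$.
Finally, $\av{(z+\zeta)^{-2}}\le\zeta^{-2}\mathcal N(\zeta)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Take $a>0$ from Proposition \ref{mass}, so that $1<\gamma<4/3$. By $(H_a)$,
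$\av{\one_{z<\zeta}}\le C\zeta^a$. Split the stress at $z=\zeta$ and use the
Cauchy--Schwarz inequality. Along any blow-up sequence for this value of $a$,
\[
|\Sigma_j|\le C\zeta^{a/2}e_j^{1/2}+C\frac{r_j^2}{\zeta\delta_j}
\qquad\text{for all }\zeta\in(0,1].
\]
Since $r_j^2/\delta_j\to0$, we get $\Sigma_j\to0$ in $L^2_{\rm loc}$. So Lemma
\ref{liou} applies with $A=0$ to every such sequence. Consequently there is
$\Lambda'$ such that, for all centres and $r\le r_0$,
\[
D(r)\ge\Lambda'r^\gamma\quad\Longrightarrow\quad D(r/2)\le2^{-3/2}D(r).
\]
As $\gamma<3/2$, iteration gives $D(r)\le Cr^\gamma$. Arguing as for \eqref{L1}, we
conclude that for all cylinders
\begin{equation}\label{sub}
\iint_{Q_\rho}|\nabla u|^2\le C\rho^{2\gamma},\qquad2\gamma>2 .
\end{equation}

It remains to use the fibrewise estimate of \cite[Proposition 4.1]{LY}, with $p=2$
and with the diffusion included. The function $F(t,x)=\|f(t,x)\|_\cH^2$ is bounded
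on $[0,T']\times\R^2$ for every $T'<T$. By \eqref{weak},
\[
LF=-2\mu\|\nabla f\|_\cH^2-2\|\nabla_Rf\|_\cH^2
+2\int_Bf\,\nabla u\,R\cdot\nabla_Rf\,\psi_\infty dR\le\frac12|\nabla u|^2F .
\]
Let $0\le t_1<t_0<T$ with $t_0-t_1\le r^2\le r_*^2$. Lemma \ref{kato} and
\eqref{sub} give
\[
\sup_{[t_1,t_0]\times\R^2}F\le2\sup_xF(t_1,x)+Cr^{2\gamma-2}\sup_{[t_1,t_0]\times\R^2}F .
\]
Fix $r$ so small that $Cr^{2\gamma-2}\le1/2$. Then $\sup_xF$ grows at most by a
factor $4$ on each time interval of length $r^2$. Hence $F$ is bounded on
$[0,T)\times\R^2$. This contradicts the blow-up criterion in Theorem \ref{local}.
Therefore $T^*=\infty$. \qed

\end{document}
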